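\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\caO}{\mathcal O}
\newcommand{\caQ}{\mathcal Q}
\newcommand{\caY}{\mathcal Y}
\newcommand{\KV}[1]{K_0(\mathrm{Var}_{#1})}
\newcommand{\Res}{\operatorname{Res}}

\title{The word problem for the Grothendieck ring of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that equality in the Grothendieck ring of varieties over
a field of characteristic zero cannot be decided by an algorithm, even
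for smooth projective varieties of a fixed dimension defined over $\Q$.
Piecewise isomorphism is also shown to be undecidable, both when one of
the two varieties is a fixed affine space and when they are known to
have the same class.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In their work on motivic measures \cite{LL}, Larsen and Lunts related
the Grothendieck ring of varieties to birational geometry by means of
an isomorphism
\begin{equation}
\KV{\C}/(\LL)\simeq \Z[SB]. \label{eq:LL}
\end{equation}
Here $\LL$ is the class of the affine line, and $\Z[SB]$ is the free
abelian group on the stable birational types of complex varieties.
They also asked whether two varieties with the same class are always
piecewise isomorphic.
Borisov \cite{borisov} gave a counterexample, and found at the same
time that $\LL$ is a zero divisor.
These phenomena have since been studied in \cite{IMOU},
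\cite{zakharevich} and \cite{LS}.

We are concerned here with the most basic question on the presentation
of this ring, its {\it word problem}: is there an algorithm which
decides whether two given varieties have the same class?
The same can be asked for piecewise isomorphism.
Both relations can be confirmed by a search when they hold, so the
issue is whether their failure can always be detected.
To our knowledge neither question has been answered.
The closest earlier results which we know are the undecidability of the
existence of rational points over function fields \cite{denef},
\cite{KR}, \cite{eisentrager}, of automorphisms sending a point into
a subvariety \cite{poonen2}, and of embeddings of affine varieties
\cite{KC}, \cite{kollar}.
A survey of decision problems for varieties is found in \cite{poonen3}.

We answer both questions in the negative.
Given a recursively enumerable set $S\subset \N$, we construct
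computable sequences of smooth projective varieties $V_n, W_n$ over
$\Q$, of dimension independent of $n$, such that
\begin{equation}
[V_n]=[W_n] \ \text{in} \ \KV{k}\quad \Longleftrightarrow \quad n\in S
\label{eq:main}
\end{equation}
for every field $k$ of characteristic zero (Thm.\ref{thm:main}).
We also show that, for a suitable fixed $N$, no algorithm recognizes
the varieties piecewise isomorphic to $\A^N$ (Thm.\ref{thm:affine}),
and that no algorithm tells which pairs with the same class are
counterexamples to the question of Larsen and Lunts
(Thm.\ref{thm:promise}).

The construction has three steps:
$$
n\ \longmapsto \ X_n\ \longmapsto \ \caY_n\ \longmapsto \ (V_n, W_n).
$$
The scheme $X_n$ is projective over a function field, and it has
a rational point exactly when $n\in S$.
We represent integers by points of twisted elliptic curves, following
Denef \cite{denef}, and we express multiplication by the isotropy of
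a quadratic form, following Kim and Roush \cite{KR}.
The form is a Pfister form which detects algebraic dependence, as in
the work of Pop \cite{pop} and Poonen \cite{poonen1}.
We carry out this step in full, because we need a projective scheme
which behaves in the same way over $\Q$ and over $\C$.

The variety $\caY_n$ is fibered in intersections of quadrics over
a fixed base $B$.
It is birational to $P=B\times \P^c$ if $n\in S$, and the fibration
has no rational section otherwise.
This does not yet give an equality of classes.
If $n\in S$, then $[\caY_n]-[P]$ is a multiple of $\LL$, but the
cofactor is obtained from a birational map which we cannot find
without knowing that $n\in S$.
We remove it with the help of Calabi--Yau threefolds $Z_1, Z_2$ of Ito,
Miura, Okawa and Ueda \cite{IMOU}, which satisfy $\LL([Z_1]-[Z_2])=0$.
The varieties $V_n$ and $W_n$ are chosen so that
$$
[V_n]-[W_n]=([Z_1]-[Z_2])([\caY_n]-[P]).
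$$
This product vanishes if $n\in S$, whatever the cofactor is, and we
prove that its image by \eqref{eq:LL} is nonzero if $n\notin S$.

Our method has limits.
The product above is always killed by $\LL$, so we obtain nothing about
the word problem for $\KV{k}[\LL^{-1}]$.
We do not treat fields of positive characteristic, and the dimensions
which we obtain are very large.

In \S 2 we collect what we need on piecewise isomorphisms and on
$Z_1, Z_2$.
The schemes $X_n$ are constructed in \S 3, and the varieties $\caY_n$
in \S 4.
In \S 5 we compare the stable birational types of products of these
varieties.
The three undecidability theorems are deduced in \S 6.

\vskip 1pc
\noindent
{\bf Notations and conventions.} \
A variety is a reduced separated scheme of finite type over a field;
it need not be connected.
The ring $\KV{k}$ is generated as a group by the isomorphism classes
$[V]$ of varieties over $k$, with the relations $[V]=[C]+[V-C]$ for
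closed subvarieties $C\subset V$.
In formulas involving varieties we often write $V+W$ for the disjoint
union and $VW$ for the product.
Extension of the base field is omitted from the notation.
A sequence of varieties over $\Q$ is {\it computable} if an algorithm
produces equations of the $n$-th term from $n$.

Let $\tau_1, \ldots , \tau_r$ be a regular system of parameters at
a smooth rational point of an irreducible variety over a field $K$.
Then its function field embeds into $K((\tau_1))\cdots ((\tau_r))$.
We call the induced valuation $v$ the {\it lexicographic valuation}.
It is trivial on $K$, its residue field is $K$, and
$v(\tau_1), \ldots , v(\tau_r)$ are positive and form a basis of its
value group.

\section{Piecewise isomorphisms and an annihilator of $\LL$}

\subsection{Piecewise isomorphisms}
Two varieties $V, W$ are {\it piecewise isomorphic}, written
$V\approx W$, if they have finite partitions into locally closed
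subvarieties which are isomorphic in pairs.
The same definition applies to constructible sets.
This is an equivalence relation compatible with sums and products.
In this subsection all varieties are defined over $\Q$.

\begin{defn}
We write $V\sim_NW$ if $V+U\approx W+U$ for some variety $U$ of
dimension at most $N$.
\end{defn}

This is again an equivalence relation compatible with sums.
It implies $[V]=[W]$, and also $VT\sim_{N+\dim T}WT$ for any
variety $T$.

\begin{lem}\label{lem:buffer}
Let $t$ be the last coordinate of $\A^{N+2}$.
Any variety of dimension at most $N$ is piecewise isomorphic to
a constructible subset of finitely many hyperplanes $t=a$ of
$\A^{N+2}$, where the numbers $a\in \Q$ can be chosen outside any given
finite set.
In particular, $V\sim_NW$ implies $V+\A^{N+2}\approx W+\A^{N+2}$.
\end{lem}

{\it Proof}:
By the primitive element theorem and noetherian induction, such
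a variety has a finite partition into pieces isomorphic to locally
closed subvarieties of $\A^{N+1}$.
We put the pieces into distinct hyperplanes.
If $V+U\approx W+U$, we embed $U$ in this way and add its complement to
both sides.
\qed

\begin{lem}\label{lem:wf}
Let $Y$ and $P$ be birational connected smooth projective varieties of
dimension $d$.
Then $Y+\A^1T\approx P+\A^1T'$ for some varieties $T, T'$ of dimension
at most $d-2$.
\end{lem}

{\it Proof}:
The conclusion defines an equivalence relation.
By the weak factorization theorem, which holds over any field of
characteristic zero \cite{AKMW}, \cite{AT}, $Y$ and $P$ are joined by
a chain of blow-ups and blow-downs of smooth varieties along smooth
centers.
Hence we may assume that $Y$ is the blow-up of $P$ along a connected
smooth subvariety $C$ of codimension $q\geq 2$.
The exceptional divisor is a Zariski locally trivial $\P^{q-1}$-bundle
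over $C$, so that $Y\approx P+\A^1\P^{q-2}C$.
\qed

\subsection{A pair of Calabi--Yau threefolds}
Let $\mathbb F$ be the flag variety of the split group of type $G_2$
over $\Q$.
It has two structures of $\P^1$-bundle
$p_i:\mathbb F\to \mathbb G_i$ ($i=1, 2$) over homogeneous varieties of
dimension five.
Let $\caO(1,1)$ be the tensor product of the pull-backs of the ample
generators of their Picard groups.
A section $s$ of $\caO(1,1)$ is also a section of the rank two bundle
$p_{i*}\caO(1,1)$, whose zero scheme we denote by
$Z_i\subset \mathbb G_i$.

\begin{thm}\label{thm:imou}\cite{IMOU}
For a general section $s$ over $\C$, $Z_1$ and $Z_2$ are connected
smooth projective threefolds with trivial canonical bundle and with
$h^{1,0}=h^{2,0}=0$, and they are not birational to each other.
\end{thm}

They have Picard number one and degrees $42$ and $14$, which is the
reason for the last assertion.
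Since the sections defined over $\Q$ are Zariski dense, we can fix one
for which Thm.\ref{thm:imou} holds.
The next lemma is the computation of \cite{IMOU}, with the base field
and the dimension kept track of.

\begin{lem}\label{lem:ann}
We have $\A^1Z_1\sim_5\A^1Z_2$ over $\Q$.
\end{lem}

{\it Proof}:
Let $M\subset \mathbb F$ be the divisor of $s$.
The map $M\to \mathbb G_i$ is an isomorphism outside $Z_i$ and
a Zariski locally trivial $\P^1$-bundle over $Z_i$.
The Bruhat decomposition of $\mathbb G_i$ has one cell in each
dimension, hence $\mathbb G_i\approx \P^5$.
Therefore $M\approx \P^5+\A^1Z_i$ for both values of $i$.
\qed

\section{Projective schemes attached to an enumerable set}

\subsection{A twisted abelian variety}
Let $E$ be the elliptic curve $y^2=x^3+x+1$ over $\Q$.
Its $j$-invariant $6912/31$ is not an integer, so its endomorphism ring
over $\C$ is $\Z$.
Set $A=E^6$, and let $G\subset SL_6(\Z)$ be the group of signed
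permutation matrices of determinant one, which acts faithfully on $A$.
Fix a smooth projective variety $B_0$ over $\Q$ birational to $A/G$.

\begin{lem}\label{lem:forms}
The complex manifold $B_0(\C)$ has a nonzero holomorphic $6$-form, and
no nonzero holomorphic $j$-form for $0<j<6$.
\end{lem}

{\it Proof}:
The form $dz_1\wedge \cdots \wedge dz_6$ on $A(\C)$ is $G$-invariant.
It descends to a rational top form on $B_0$, which is square integrable
and therefore holomorphic.
Conversely, holomorphic forms on $B_0$ pull back injectively to
$G$-invariant holomorphic forms on $A$.
The diagonal matrices in $G$ act diagonally in the basis $dz_I$.
If $0<|I|<6$, then changing the signs of one coordinate in $I$ and of
one outside $I$ sends $dz_I$ to $-dz_I$.
Hence no such $dz_I$ occurs in an invariant form.
\qed

\vskip 1pc
For $k=\Q$ or $\C$, put $L_k=k(A)$ and $F_k=L_k^G=k(B_0)$.
We write $L=L_{\Q}$ and $F=F_{\Q}$.
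Then $L/F$ is Galois with group $G$, and $L\otimes_FF_k=L_k$.
Let $A'$ be the generic fiber of the first projection
$(A\times A)/G\to A/G$, where $G$ acts diagonally.
It is an abelian variety over $F$ with a canonical isomorphism
$A'_L\simeq A_L$, and $A'(F_k)$ is the group of $G$-equivariant
rational maps $A_k\dashrightarrow A_k$.

Such a map is the sum of a constant and an endomorphism given by an
integral matrix commuting with $G$.
This matrix is diagonal because it commutes with the diagonal elements
of $G$, and scalar because it commutes with the $3$-cycles.
Taking the scalar, we obtain a homomorphism
$$
\nu :A'(F_k)\to \Z.
$$
For $l\in \Z$, multiplication by $l$ is a point
$\langle l\rangle \in A'(F)$ with $\nu (\langle l\rangle )=l$.

\subsection{A quadric bundle which detects multiplication}
Consider the function $f=x^2+1$ as a morphism $E\to \P^1$.
It has a simple zero at $\xi =(\sqrt{-1}, 1)\in E(\C)$.
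Let $\caQ\to A$ be the pull-back by $(f, \ldots , f):A\to (\P^1)^6$ of
the hypersurface
$$
\sum_{I\subset \{1, \ldots , 6\}}(-1)^{|I|}
\Big(\prod_{j\in I}\lambda_j\prod_{j\notin I}\mu_j\Big)T_I^2=0
$$
in $(\P^1)^6\times \P^{63}$, where $(\lambda_j:\mu_j)$ are the
coordinates of the $j$-th line.
Then $\caQ$ is a projective scheme over $\Q$.
Let $\theta =(\theta_j)$ be a point of $A$ with values in a field.
If some $f(\theta_j)$ is $0$ or $\infty $, then one of the coefficients
vanishes, so the fiber $\caQ_{\theta }$ has a rational point.
Otherwise $\caQ_{\theta }$ is the quadric of the Pfister form
\begin{equation}
\langle 1, -f(\theta_1)\rangle \otimes \cdots \otimes
\langle 1, -f(\theta_6)\rangle . \label{eq:pfister}
\end{equation}

Let $\eta =(\eta_j)\in A(L)$ be the generic point.
For $a, b, c\in A'(F_k)\subset A(L_k)$, define
$\theta =\theta (a, b, c)\in A(L_k)$ by
\begin{equation}
\theta_j=a_j+\eta_{j+3}, \qquad \theta_{j+3}=c_j+b_{j+3}
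\qquad (j=1, 2, 3). \label{eq:theta}
\end{equation}
These formulas make sense for points with values in any $F$-algebra.
Hence they define a morphism $\theta :(A')^3\to \Res_{L/F}(A_L)$ to the
Weil restriction.

\begin{lem}\label{lem:sound}
Let $a, b, c\in A'(F_{\C})$.
If $\theta (a, b, c)$ lifts to $\caQ(L_{\C})$, then
$\nu (c)=\nu (a)\nu (b)$.
\end{lem}

{\it Proof}:
We regard $\theta $ as a morphism $A_{\C}\to A_{\C}$.
Its linear part consists of three copies of the matrix
$$
\begin{pmatrix}\nu (a) & 1 \\ \nu (c) & \nu (b)\end{pmatrix}.
$$
If $\nu (c)\neq \nu (a)\nu (b)$, then $\theta $ is \'{e}tale and
surjective.
Hence $f(\theta_1), \ldots , f(\theta_6)$ is a regular system of
parameters at a point lying over $(\xi , \ldots , \xi )$.
For the lexicographic valuation, the values of the $64$ coefficients of
\eqref{eq:pfister} are pairwise distinct modulo $2$.
When the form is evaluated at a nonzero vector, its nonzero terms
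therefore have distinct values, and their sum is not zero.
Thus $\theta $ does not lift.
\qed

\begin{lem}\label{lem:complete}
For $l, m\in \Z$, the point
$\theta (\langle l\rangle , \langle m\rangle , \langle lm\rangle )$
lifts to $\caQ(L)$.
\end{lem}

{\it Proof}:
In this case \eqref{eq:theta} gives $\theta_{j+3}=m\theta_j$.
Hence $\theta $ is defined over the subfield $K\simeq \Q(E^3)$ of $L$
given by the surjection $(\theta_1, \theta_2, \theta_3):A\to E^3$.
We may assume that no $f(\theta_j)$ is $0$ or $\infty $.

The field $K'=K(\sqrt{-1})$ has transcendence degree $3$ over a totally
imaginary number field, so its cohomological $2$-dimension is at most
$5$ \cite[II, \S 4.2, \S 4.4]{serre}.
Since $f(\theta_1)$ is the norm of $x(\theta_1)+\sqrt{-1}$, the cup
product of the classes of $f(\theta_1), \ldots , f(\theta_6)$ in
$H^6(K, \Z/2)$ is a corestriction from $H^6(K', \Z/2)=0$.
By Voevodsky's isomorphism $K_6^M(K)/2\simeq H^6(K, \Z/2)$
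\cite{voevodsky}, the corresponding symbol vanishes in $K_6^M(K)/2$.

Let $I$ be the fundamental ideal of the Witt ring of $K$.
Milnor's map $K_6^M(K)/2\to I^6/I^7$ \cite{milnor} sends this symbol to
the class of \eqref{eq:pfister}, which thus lies in $I^7$.
A nonzero anisotropic form in $I^7$ has dimension at least $2^7$
\cite{AP}.
Hence \eqref{eq:pfister} is isotropic over $K$.
\qed

\subsection{The schemes $X_n$}
From now on we fix a recursively enumerable set $S\subset \N$.

\begin{prop}\label{prop:X}
There are integers $e\geq 2$, $m\geq 1$ and an algorithm which assigns
to $n\in \N$ quadratic forms $f_1, \ldots , f_m$ in $e+1$ variables
over $F$, such that their common zero scheme $X_n\subset \P^e_F$ has
the following properties.
If $n\in S$, then $X_n(F)\neq \emptyset $.
If $n\notin S$, then $X_n(F_{\C})=\emptyset $.
\end{prop}

{\it Proof}:
By the theorem of Davis, Putnam, Robinson and Matiyasevich
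\cite{matiyasevich}, there is an integral polynomial which has an
integral zero with first coordinate $n$ if and only if $n\in S$.
Introducing new variables, we replace it with a finite system
$\Sigma $ of equations in $t_1, \ldots , t_s$ of the types
$$
t_i=1, \qquad t_i+t_j=t_l, \qquad t_it_j=t_l.
$$

Since $L/F$ is finite and separable, $R=\Res_{L/F}(\caQ_L)$ is
projective over $F$, and $R(F_k)=\caQ(L_k)$.
Take the product of $(A')^s$, with coordinates $a_1, \ldots , a_s$, and
of one copy of $R$ for each equation of the third type.
Let $X$ be the closed subscheme defined by one condition for each
equation of $\Sigma $.
According to the type, the condition is that $a_i=\langle 1\rangle $,
that $a_i+a_j=a_l$, or that the point of the corresponding copy of $R$
lies over $\theta (a_i, a_j, a_l)$.
Let $X_n$ be the fiber of $a_1:X\to A'$ over $\langle n\rangle $.

If $(t_i)$ is a solution of $\Sigma $ with $t_1=n$, then
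Lem.\ref{lem:complete} gives a point of $X_n(F)$ with
$a_i=\langle t_i\rangle $.
If $X_n(F_{\C})$ has a point, then Lem.\ref{lem:sound} shows that
$t_i=\nu (a_i)$ is a solution of $\Sigma $ with $t_1=n$.

It remains to write down equations.
Embed $A'$ into some $\P^{e'}$, and $X$ into $\P^{e'}\times \P^e$ so
that the first projection is $a_1$.
After a Veronese embedding of the second factor we may assume that
$e\geq 2$, and that $X$ is defined by $m\geq 1$ bihomogeneous forms of
degree two in the second set of variables.
These data and the group law of $A'$ do not depend on $n$.
Given $n$, we compute coordinates of $\langle n\rangle $ by repeated
addition, and we substitute them for the first set of variables.
\qed

\section{Intersections of quadrics}

\subsection{A variety whose rationality is governed by a point}
Let $K_0\subset K$ be fields of characteristic zero.
Let $X\subset \P^e_{K_0}$ be the zero scheme of quadratic forms
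$f_1, \ldots , f_m$, where $e\geq 2$.
Choose $w_j, \sigma_{il}\in K^{\times }$ for $1\leq i, j\leq m$ and
$0\leq l\leq e$.
We introduce vectors of variables $x_j=(x_{j0}, \ldots , x_{je})$ and
$z_i=(z_{i0}, \ldots , z_{ie})$, and we let
$Y\subset \P_K^{2m(e+1)-1}$ be the zero scheme of
\begin{equation}
Q_i=\sum_{j=1}^mw_jf_i(x_j)+\sum_{l=0}^e
\left(x_{il}z_{il}+\sigma_{il}z_{il}^2\right)
\qquad (1\leq i\leq m). \label{eq:Q}
\end{equation}

The first lemma below is an instance of the classical projection of an
intersection of quadrics from a linear subspace, for which see
\cite[\S 2]{CSS}.
The second one adapts Springer's argument \cite{springer} for quadratic
forms over a valued field.

\begin{lem}\label{lem:rational}
The scheme $Y$ is geometrically integral of dimension
$c=2m(e+1)-m-1$.
If $X(K_0)\neq \emptyset $, then $Y$ is birational to $\P^c$ over $K$.
\end{lem}

{\it Proof}:
The form $\sigma_{i0}^{-1}Q_i$ is monic in $z_{i0}$, and it does not
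involve $z_{i'}$ for $i'\neq i$.
Hence the ring $\overline{K}[x, z]/(Q_1, \ldots , Q_m)$ is free over
$\overline{K}[x]$, and it embeds into the coordinate ring of the
generic fiber over the $x$-space.
This fiber is a product of $m$ affine quadrics whose quadratic parts
have rank $e+1\geq 3$, so it is geometrically integral.
The first assertion follows.

Let $p\in K_0^{e+1}$ be a nonzero vector with $f_i(p)=0$ for all $i$.
Write $x_j=u_jp+x_j'$, where $u_j$ is a scalar and $x_j'$ lies in
a fixed complement of the line spanned by $p$.
If $b_i$ denotes the polar form of $f_i$, then
$$
Q_i=\sum_{j=1}^m\big(w_jb_i(p, x_j')+\delta_{ij}\, p\cdot z_i\big)u_j
+Q_i(x', z).
$$
These are $m$ linear equations in $u_1, \ldots , u_m$.
Their determinant $\Delta (x', z)$ is not zero, because
$\Delta (0, z)=\prod_ip\cdot z_i$.
Forgetting the $u_j$ thus gives an isomorphism from the open subset
$\Delta \neq 0$ of $Y$ onto the open subset $\Delta \neq 0$ of $\P^c$.
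\qed

\begin{lem}\label{lem:pointless}
Let $v$ be a valuation of $K$ with value group $\Gamma $, which is
trivial on $K_0$ and has residue field $K_0$.
Suppose that the values of the $m(e+2)$ elements $w_j, \sigma_{il}$ are
negative and pairwise distinct modulo $2\Gamma $.
If $X(K_0)=\emptyset $, then $Y(K)=\emptyset $.
\end{lem}

{\it Proof}:
Let $(x, z)$ be a nonzero vector over $K$.
Put $v(x_j)=\min_lv(x_{jl})$ and
$$
\alpha_j=v(w_j)+2v(x_j), \qquad \beta_{il}=v(\sigma_{il})+2v(z_{il}).
$$
The finite ones among these are pairwise distinct, so their minimum
$\gamma $ is attained exactly once.
We have $v(w_jf_i(x_j))\geq \alpha_j$, and any nonzero mixed term of
\eqref{eq:Q} satisfies
$$
2v(x_{il}z_{il})\geq \alpha_i+\beta_{il}-v(w_i)-v(\sigma_{il})>2\gamma .
$$

If $\gamma =\beta_{il}$, then $\sigma_{il}z_{il}^2$ is the only term of
$Q_i$ of value $\gamma $.
If $\gamma =\alpha_j$, we divide $x_j$ by a coordinate of least value
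and reduce it to a point of $\P^e(K_0)$.
This point is not on $X$, hence $v(f_i(x_j))=2v(x_j)$ for some $i$.
Then $w_jf_i(x_j)$ is the only term of $Q_i$ of value $\gamma $.
In either case $Q_i(x, z)\neq 0$.
\qed

\subsection{The varieties $\caY_n$}
Let $e$ and $m$ be as in Prop.\ref{prop:X}, and put
$$
r=m(e+2), \qquad B=B_0\times E^r, \qquad P=B\times \P^c,
\qquad d=\dim P.
$$
Let $\tau_1, \ldots , \tau_r\in \Q(B)$ be the pull-backs of the local
parameter $x/y$ at the origin of the $r$ copies of $E$.
We apply \S 4.1 to $X_n$ and to the fields $F\subset \Q(B)$, taking
$\tau_1^{-1}, \ldots , \tau_r^{-1}$ for the elements
$w_j, \sigma_{il}$.
Denote the resulting variety over $\Q(B)$ by $Y_n$.

Let $\caY_n$ be a projective resolution of the closure of $Y_n$ in
$B\times \P^{2m(e+1)-1}$.
It exists by Hironaka's theorem \cite{hironaka}, and it can be found by
enumerating the blow-ups of this closure along nonzero ideals and
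testing them for smoothness.
Thus $(\caY_n)$ is a computable sequence of smooth projective varieties
over $\Q$.
By Lem.\ref{lem:rational}, they are geometrically connected of
dimension $d$, and the generic fiber of $\caY_n\to B$ is geometrically
integral.

\begin{prop}\label{prop:Y}
If $n\in S$, then $\caY_n$ is birational to $P$ over $\Q$.
If $n\notin S$, then $Y_n(\C(B))=\emptyset $.
\end{prop}

{\it Proof}:
The first assertion follows from Prop.\ref{prop:X} and
Lem.\ref{lem:rational}.
For the second one, we regard $\C(B)$ as the function field of $E^r$
over $F_{\C}$.
The lexicographic valuation defined by $\tau_1, \ldots , \tau_r$
satisfies the assumptions of Lem.\ref{lem:pointless} with
$K_0=F_{\C}$, and $X_n(F_{\C})$ is empty by Prop.\ref{prop:X}.
\qed

\section{Stable birational types of products}

In this section we work over $\C$, and we fix an integer $h\geq 1$.
Lem.\ref{lem:forms} and the K\"{u}nneth formula have two consequences.
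First, $Z_i\times B^h$ has a nonzero holomorphic top form, so it is not
uniruled.
Second, every holomorphic $3$-form on $B^h$ is a sum of products of
holomorphic $1$-forms.

\begin{lem}\label{lem:cancel}
The varieties $Z_1\times B^h$ and $Z_2\times B^h$ are not birational.
\end{lem}

{\it Proof}:
Suppose that $\psi :Z_1\times B^h\dashrightarrow Z_2\times B^h$ is
birational, and let $\rho :Z_2\times B^h\dashrightarrow Z_1$ be the
first component of $\psi^{-1}$.
Let $\omega_i$ be a nonzero holomorphic $3$-form on $Z_i$.
Since $h^{1,0}(Z_2)=h^{2,0}(Z_2)=0$, we can write
$$
\rho^*\omega_1=\kappa \, \omega_2+\varphi
$$
with $\kappa \in \C$ and a holomorphic $3$-form $\varphi $ on $B^h$.

Restricting $\psi $ to $Z_1\times \{t\}$ for general $t$, we obtain
$(\alpha , \beta ):Z_1\dashrightarrow Z_2\times B^h$ whose composite
with $\rho $ is the identity.
As $h^{1,0}(Z_1)=0$, the pull-back $\beta^*$ kills all holomorphic
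$1$-forms, and hence $\varphi $.
Therefore $\omega_1=\kappa \, \alpha^*\omega_2$.
In particular $\kappa \neq 0$ and $\alpha $ is dominant.

Restricting $\rho $ to $Z_2\times \{t'\}$ for general $t'$, we obtain
$\gamma :Z_2\dashrightarrow Z_1$ with
$\gamma^*\omega_1=\kappa \, \omega_2$.
It follows that $(\gamma \alpha )^*\omega_1=\omega_1$.
Integrating $\omega_1\wedge \overline{\omega }_1$, we see that
$\gamma \alpha $ has degree one.
Then $\alpha $ is birational, contrary to Thm.\ref{thm:imou}.
\qed

\begin{prop}\label{prop:types}
Suppose that $n\notin S$.
Let $i\in \{1, 2\}$ and $0\leq a\leq h$.
If $Z_i\times \caY_n^a\times P^{h-a}$ is stably birational to
$Z_1\times P^h$, then $i=1$ and $a=0$.
\end{prop}

{\it Proof}:
Put $T_i=Z_i\times B^h$.
The variety $Z_i\times \caY_n^a\times P^{h-a}$ maps onto $T_i$ with
geometrically integral generic fiber.
By assumption, a purely transcendental extension $\Omega $ of its
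function field is isomorphic over $\C$ to $\C(T_1\times \P^q)$ for
some $q$.
The subfield $\C(T_i)$ is algebraically closed in $\Omega $, and its
inclusion corresponds to a dominant rational map
$$
T_1\times \P^q\dashrightarrow T_i.
$$
Since $T_i$ is not uniruled, this map is constant on $\{t\}\times \P^q$
for general $t$.
Hence $\C(T_i)$ is contained in the subfield $\C(T_1)$ of
$\C(T_1\times \P^q)$.
The two fields have the same transcendence degree, so they coincide.
Lem.\ref{lem:cancel} now gives $i=1$.

We have also shown that $\Omega $ is purely transcendental over
$\C(T_i)$.
Suppose that $a\geq 1$, and regard $\Omega $ as an extension of $\C(B)$
through the first factor of $B^h$.
Then $Y_n$ has a point over $\Omega $, and $\Omega $ is isomorphic over
$\C(B)$ to the function field of $B\times T$, where
$T=Z_i\times B^{h-1}\times \P^q$.
Restricting this point to $B\times \{t\}$ for general $t\in T(\C)$, we
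obtain a point of $Y_n(\C(B))$.
This contradicts Prop.\ref{prop:Y}.
\qed

\section{Undecidability}

\subsection{The main theorem}
Define smooth projective varieties over $\Q$ of pure dimension $d+3$ by
$$
V_n=Z_1\caY_n+Z_2P, \qquad W_n=Z_2\caY_n+Z_1P.
$$
Both sequences are computable.

\begin{prop}\label{prop:yes}
If $n\in S$, then $V_n\sim_{d+3}W_n$ over $\Q$.
\end{prop}

{\it Proof}:
By Prop.\ref{prop:Y} and Lem.\ref{lem:wf}, we have
$\caY_n+\A^1T\approx P+\A^1T'$, where $T$ and $T'$ have dimension at
most $d-2$.
Put $U=\A^1Z_1T+\A^1Z_2T'$.
Then
\begin{align*}
V_n+U&=Z_1(\caY_n+\A^1T)+Z_2(P+\A^1T') \\
&\approx Z_1(P+\A^1T')+Z_2(\caY_n+\A^1T) \\
&=W_n+\A^1Z_1T'+\A^1Z_2T.
\end{align*}
Lem.\ref{lem:ann} shows that $\A^1Z_1T'+\A^1Z_2T\sim_{d+3}U$.
Since $\dim U\leq d+2$, the assertion follows.
\qed

\begin{thm}\label{thm:main}
For every field $k$ of characteristic zero and every $n\in \N$, the
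following conditions are equivalent:
\begin{enumerate}
\item $n\in S$.
\item $[V_n]=[W_n]$ in $\KV{k}$.
\item $[V_n]=[W_n]$ in $\big(\KV{k}/(\LL)\big)\otimes \Q$.
\end{enumerate}
Consequently, there is an integer $D$ such that no algorithm decides
whether two smooth projective varieties of dimension $D$ defined over
$\Q$ have the same class in $\KV{k}$.
\end{thm}

{\it Proof}:
Prop.\ref{prop:yes} shows that (1) implies (2), and (2) clearly
implies (3).
Assume (3).
This identity involves only finitely many varieties and relations, so
it holds over a finitely generated subfield of $k$.
Embedding that subfield into $\C$, we may assume that $k=\C$.

The isomorphism \eqref{eq:LL} of \cite{LL} sends the class of
a connected smooth projective variety $T$ to its stable birational type
$\{T\}$.
As $\Z[SB]$ is torsion free, we obtain
$$
\{Z_1\caY_n\}+\{Z_2P\}=\{Z_2\caY_n\}+\{Z_1P\}.
$$
Hence $Z_1P$ is stably birational to $Z_1\caY_n$ or to $Z_2P$.
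By Prop.\ref{prop:types} with $h=1$, this is impossible unless
$n\in S$.

For the last assertion, we take for $S$ a recursively enumerable set
which is not recursive.
\qed

\begin{cor}
Let $\mu_1, \mu_2, \ldots $ be homomorphisms from $\KV{k}$ to abelian
groups.
Suppose that an algorithm decides, given $j$ and varieties $V, W$ over
$\Q$, whether $\mu_j([V])=\mu_j([W])$.
Then the $\mu_j$ have a common kernel different from zero.
\end{cor}

{\it Proof}:
Otherwise $n\notin S$ would be equivalent to the existence of $j$ with
$\mu_j([V_n])\neq \mu_j([W_n])$.
The complement of $S$ would then be recursively enumerable, which is
false when $S$ is not recursive.
\qed

\subsection{Undecidability of piecewise isomorphism}

\begin{thm}\label{thm:affine}
Put $N=d+5$.
There is a computable sequence of varieties $H_n$ over $\Q$ such that,
for every field $k$ of characteristic zero, the following conditions
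are equivalent:
\begin{enumerate}
\item $n\in S$.
\item $H_n\approx \A^N$ over $k$.
\item $[H_n]=\LL^N$ in $\KV{k}$.
\end{enumerate}
\end{thm}

{\it Proof}:
By Lem.\ref{lem:buffer}, $W_n$ is piecewise isomorphic to
a constructible subset $W_n^*$ of finitely many parallel hyperplanes of
$\A^N$, and we can find such a subset by a search.
Let $H_n$ be the disjoint union of $V_n$ and the pieces of a partition
of $\A^N-W_n^*$ into locally closed subvarieties.

If $n\in S$, then $V_n+U\approx W_n+U$ with $\dim U\leq N-2$ by
Prop.\ref{prop:yes}.
We can embed $U$ piecewise into hyperplanes disjoint from $W_n^*$, so
that $\A^N-W_n^*\approx U+R$ for some variety $R$.
Then
$$
H_n\approx V_n+U+R\approx W_n+U+R\approx \A^N.
$$
Thus (1) implies (2), which implies (3).
Since $[H_n]-\LL^N=[V_n]-[W_n]$, Thm.\ref{thm:main} shows that (3)
implies (1).
\qed

\vskip 1pc
In the last theorem the obstruction to a piecewise isomorphism is the
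class itself.
We finally show that the problem remains undecidable when this
obstruction vanishes.

\begin{thm}\label{thm:promise}
There are computable sequences of smooth varieties $V_n', W_n'$ over
$\Q$, of dimension $4d+4$, such that $[V_n']=[W_n']$ in $\KV{\Q}$ for
all $n$, and such that, for every field $k$ of characteristic zero,
$V_n'\approx W_n'$ over $k$ if and only if $n\in S$.
\end{thm}

{\it Proof}:
For $I\subset \{1, 2, 3, 4\}$, let $D_I$ be the product of four factors
whose $j$-th factor is $\caY_n$ if $j\in I$ and $P$ otherwise.
Let $D_+$ (resp.\ $D_-$) be the disjoint union of the $D_I$ with $|I|$
even (resp.\ odd), and put
\begin{align*}
V_n'&=\A^1Z_1D_++\A^1Z_2D_-+\A^{4d+3}, \\
W_n'&=\A^1Z_2D_++\A^1Z_1D_-+\A^{4d+3}.
\end{align*}
Their classes are equal by Lem.\ref{lem:ann}.

Suppose that $n\in S$.
By Prop.\ref{prop:Y}, we have $\caY_n\approx U+C$ and $P\approx U+C'$,
where $C$ and $C'$ have dimension at most $d-1$.
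Expand every $D_I$ accordingly.
To a term which contains a factor $U$, attach the first position $j$ at
which $U$ occurs.
Adding $j$ to $I$ or removing it from $I$ matches such terms of $D_+$
with those of $D_-$.
Hence there is a variety $R$ such that
$$
D_{\pm }\approx R+C_{\pm }, \qquad \dim C_{\pm }\leq 4d-4.
$$
The parts of $V_n'$ and $W_n'$ coming from $R$ are the same, and
Lem.\ref{lem:ann} gives
$$
\A^1Z_1C_++\A^1Z_2C_-\sim_{4d+1}\A^1Z_2C_++\A^1Z_1C_-.
$$
Therefore $V_n'\approx W_n'$ over $\Q$ by Lem.\ref{lem:buffer}.

Conversely, suppose that $V_n'\approx W_n'$ over $k$.
As in the proof of Thm.\ref{thm:main}, we may assume that $k=\C$.
A piecewise isomorphism matches the irreducible components of maximal
dimension by birational maps.
Hence the component $\A^1Z_1P^4$ of $V_n'$ is birational to
$\A^1Z_2D_I$ with $|I|$ even, or to $\A^1Z_1D_I$ with $|I|$ odd.
By Prop.\ref{prop:types} with $h=4$, either case forces $n\in S$.
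\qed

\end{document}
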